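\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\K{\mathbb{K}}

\title{The classification of norming hypergraph pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Hatami generalized the $L_p$ norms and the Gowers norms to functionals indexed by pairs of weighted hypergraphs, and found necessary conditions for the triangle inequality. We give conditions that are necessary and sufficient: every such norm is built from a labelled diagram of a finite Coxeter group, and we determine which diagrams occur.

In particular, a graph is weakly norming exactly when it is a reflection graph. We also determine the norming graphs, which answers a question of Lov\'asz. The answer differs from the two that had been conjectured. Finally, we prove Hatami's conjecture on Hanner's inequality.
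\end{abstract}

\noindent{\sc Keywords:} Gowers norms, graph norms, reflection groups, Hanner's inequality.

\section{Introduction}

Take a bounded measurable $f:[0,1]^2\to\R$, and put $K(x,x')=\int f(x,y)f(x',y)\,dy$. The Gowers $2$-uniformity norm of $f$ is $(\int K^2)^{1/4}$. Two close relatives of this expression are
\begin{equation}\label{eq:five}
\Big(\int\prod_{1\le i<j\le5}K(x_i,x_j)^2\,dx_1\cdots dx_5\Big)^{1/40}
\end{equation}
and
\begin{equation}\label{eq:three}
\Big(\int\prod_{1\le i<j\le3}K(x_i,x_j)^3\,dx_1dx_2dx_3\Big)^{1/18}.
\end{equation}
Each is obtained by placing a copy of $f$ on every edge of a highly symmetric bipartite graph and integrating. We shall see that the first is a norm and the second is not. Lov\'asz asked which graphs give norms in this way. They are called \emph{norming}, and those that give a norm when $f$ is replaced by $|f|$ are called \emph{weakly norming}. Hatami took up the question in \cite{H10}. In \cite{H09} he extended it to complex functions of $k$ variables, with arbitrary powers of $f$ and $\overline f$ on each edge. His structure theorem (Theorem~\ref{thm:hatami} below) restricts the powers to two types, but leaves open which hypergraphs can carry them. In this article we complete that theorem to a classification, Theorem~\ref{thm:main}.

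The closest earlier work is that of Conlon and Lee \cite{CL}. They attached a \emph{reflection hypergraph} to a finite reflection group and $k$ parabolic subgroups, and proved that it is weakly norming. If the subgroups intersect trivially, the hypergraph is called \emph{stable}, and they showed that it gives a semi-norm without absolute values. In the opposite direction, weakly norming graphs are known to have isomorphic components \cite{GHL} and to be edge-transitive \cite{Sid}, and edge-transitivity is not sufficient \cite{KMPW}. Lee and Sidorenko \cite{LS} proved that the real and complex problems for graphs are equivalent, and ruled out several families, including the hypercubes of dimension at least three, as norming graphs. The following answers have been conjectured; the terms are defined in Section~\ref{sec:reflection}.
\begin{itemize}
\item[(C1)] A connected graph is weakly norming if and only if its cut involutions generate an edge-transitive group \cite[Conjectures 6.1 and 6.2]{CL}.
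\item[(C2)] The same holds for norming graphs and stable involutions \cite[Conjecture 6.3]{CL}.
\item[(C3)] Every norming graph is a stable reflection graph (Conlon; see \cite[Conjecture 1.4]{LS}).
\end{itemize}
We prove (C1), together with the stronger statement that every weakly norming hypergraph is a reflection hypergraph. The norming graphs turn out to lie strictly between the predictions of (C2) and (C3). The condition in (C2) is necessary, but (\ref{eq:three}) shows that it is not sufficient. Conjecture (C3) holds for connected graphs without twin vertices, but (\ref{eq:five}) is a connected counterexample. The necessity in (C2) also proves the positive graph conjecture for norming graphs, a case raised in \cite{Pos}.

The main difficulty is to produce symmetries from an inequality. This is done in Lemma~\ref{lem:key}: a positive semi-definite quadratic form defined by a hypergraph is always explained by a reflection of that hypergraph. The reflections so obtained act on an eigenspace of the hypergraph as a finite reflection group, and this action splits off a tensor factor.

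Several of our tools have precedents. The first variation of the H\"older inequality was used in \cite{Sid}, and second-order tests in \cite{KMPW,LSch}. Isolating terms by high powers, passing positivity to subgraphs, and deducing endomorphisms from positivity are ideas from \cite{Pos}. The use of an eigenspace is in the spirit of \cite{LovS}. Separating involutions are known to lead to Coxeter groups for mirror graphs \cite{Marc} and for edge-convex tensor invariants \cite{GJ}; in those settings the involutions are part of the hypothesis.

In Section~\ref{sec:geometry} we turn to the geometry of these spaces and prove the Hanner inequality conjectured in \cite{H09}.

\subsection{Notation and definitions}

Fix $k\ge1$. A \emph{hypergraph} $G$ consists of disjoint finite sets $V_1,\dots,V_k$ and a set of edges $E\subseteq V_1\times\dots\times V_k$. We regard an edge both as a tuple and as a set. The vertices in $V_i$ have \emph{colour} $i$. We write $V_D=\bigcup_{i\in D}V_i$ for $D\subseteq[k]$, and $V=V_{[k]}$. Except in Section~\ref{sec:forms}, hypergraphs have at least one edge and no isolated vertices. All homomorphisms preserve colours. Two vertices are \emph{adjacent} if they lie in a common edge, and the components of a set of vertices are taken with respect to this relation. The tensor product $G\otimes G'$ has colour classes $V_i\times V_i'$ and edge set $E\times E'$.

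Measure spaces $(\Omega,\mu)$ are $\sigma$-finite. A \emph{finite space} is a finite set with positive point masses. For $x\in\Omega^V$ and a tuple $a$ of vertices, $x_a$ is the corresponding tuple of points. For functions $f_e$ on $\Omega^k$ put
$$t_G((f_e))=\int\prod_{e\in E}f_e(x_e)\,d\mu^V(x),$$
and write $t_G(f)$ when every $f_e$ equals $f$.

Following \cite{H09}, a \emph{hypergraph pair} $H=(\alpha,\beta)$ on $G$ is a pair of functions $E\to[0,\infty)$ with $\alpha+\beta>0$. Put $|H|=\sum_e(\alpha(e)+\beta(e))$ and
$$\|f\|_H=\Big(\int\prod_{e\in E}f(x_e)^{\alpha(e)}\,\overline{f(x_e)^{\beta(e)}}\Big)^{1/|H|}.$$
The pair is \emph{(semi-)norming} if, for every measure space, the integral is nonnegative and $\|\cdot\|_H$ is a (semi-)norm on the complex functions with $\|\,|f|\,\|_H<\infty$.

The pair is of \emph{Type I with parameter $p$} if $\alpha=\beta=p/2$. It is of \emph{Type II} if $\{\alpha(e),\beta(e)\}=\{0,1\}$ for every $e$. In the latter case we write $H=(G,\varepsilon)$, where $\varepsilon=\alpha-\beta$ is a sign on each edge, and we let $t_{G,\varepsilon}((f_e))$ be $t_G$ with the functions on negative edges conjugated.

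\begin{theorem}[{Hatami \cite[Theorem 2.1 and Lemma 2.10]{H09}}]\label{thm:hatami}
A semi-norming pair $H$ is of Type I with parameter $p\ge1$, or of Type II.\footnote{The argument in \cite{H09} examines one edge at a time. To see that the two kinds of edge cannot be mixed, let $h$ consist of independent random signs on $[n]^k$, with the uniform probability measure on $[n]$. If both kinds occur, then in probability $\|h\|_H\to0$, while $\|1+2h\|_H$ tends to a limit larger than $\|1\|_H=1$.} For Type I,
$$t_G((f_e))\le\prod_e t_G(f_e)^{1/|E|}\qquad\text{for all }f_e\ge0.$$
For Type II, $|t_{G,\varepsilon}((f_e))|\le\prod_e\|f_e\|_H$ for all complex $f_e$.
\end{theorem}

\subsection{Graph norms and reflection groups}\label{sec:reflection}

A \emph{cut involution} is an automorphism $\phi$ with $\phi^2=\mathrm{id}$, together with a partition of its non-fixed vertices into two \emph{halves} $L$ and $R=\phi(L)$ such that no edge meets both. It is \emph{stable} if it fixes no edge. These notions come from \cite{CL}. We say that $\phi$ \emph{separates} two edges if they meet different halves, and we let $N_\phi$ be the set of vertices all of whose edges are fixed.

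A \emph{mirror} is a cut involution whose halves are nonempty and connected. If $L'$ is a component of a half of a cut involution $\phi$, then the map that equals $\phi$ on $L'\cup\phi(L')$ and fixes everything else is a mirror. Hence every cut involution is a product of mirrors.

Let $W$ be a finite reflection group on a Euclidean space $U$, with no nonzero fixed vector. Let $C$ be a closed chamber and $S$ the set of simple reflections, which are the nodes of the Coxeter diagram. For $S'\subseteq S$, let $W_{S'}$ be the group generated by $S'$ and $U_{S'}$ the span of its roots. We use the following standard facts \cite[Chapters 1, 2 and 6]{Hum}.
\begin{itemize}
\item[(R1)] Every orbit meets $C$ exactly once. The stabilizer of a point of $C$ is generated by the simple reflections that fix it, and every $W_{S'}$ is such a stabilizer. Also $W_{S'}\cap W_{S''}=W_{S'\cap S''}$.
\item[(R2)] A conjugation-invariant set of reflections that generates $W$ contains every reflection of $W$. A simple reflection permutes the positive roots other than its own.
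\item[(R3)] We have $W=\prod W_Y$ and $U=\bigoplus U_Y$, where $Y$ runs over the components of the diagram. The $U_Y$ are irreducible and pairwise non-isomorphic $W$-modules.
\end{itemize}
For $s\in S$, the \emph{fold} $P_s:U\to U$ applies $s$ to the points on the negative side of its wall and fixes all other points. A fold that moves a point increases its inner product with a given interior point of $C$. Therefore:
\begin{itemize}
\item[(R4)] Running $|W|$ times through the folds $P_s$, $s\in S$, maps $U$ into $C$.
\end{itemize}

\begin{definition}
A \emph{labelled diagram} $\Delta$ is the Coxeter diagram of a finite reflection group, possibly empty, with a label $c(s)\subseteq[k]$ on each node. A node is \emph{blank} if its label is empty, and we require that no component be entirely blank. Put $S_i=\{s:i\notin c(s)\}$, and let $I=\bigcap_iS_i$ be the set of blank nodes. The \emph{reflection hypergraph} $G(\Delta)$ has $V_i=W/W_{S_i}$ and edges $(wW_{S_1},\dots,wW_{S_k})$ for $w\in W$.
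\end{definition}

This is the construction of \cite{CL}, and the stable case is $I=\emptyset$. The edges correspond to the cosets $wW_I$, and disjoint unions of diagrams give tensor products. Choose $\omega_i\in C$ with stabilizer $W_{S_i}$, and put $\omega=\sum_i\omega_i$, whose stabilizer is $W_I$. We identify the vertex $wW_{S_i}$ with the point $w\omega_i$, carrying colour $i$, and the edge $wW_I$ with the point $w\omega$. The vertices of an edge lie in one closed chamber. So each reflection is a cut involution whose halves are the two sides of its wall.

Let $\varepsilon_\Delta(wW_I)$ be $+1$ or $-1$ according as the number of positive roots having negative inner product with $w\omega$ is even or odd. By (R2), a simple reflection reverses the sign of every edge that it moves.

\begin{definition}
For $Y\subseteq S$ put $c(Y)=\bigcup_{s\in Y}c(s)$. A component of $\Delta$ is \emph{full} if it has no blank node. A \emph{gap} is a component $X$ of the subdiagram on $I$. For a gap $X$, let $D(X)$ be the intersection of the labels of the nodes outside $X$ that are joined to $X$. We call $\Delta$ \emph{admissible} if for every gap $X$ there is a full component $Y$ with $c(Y)\subseteq D(X)$.
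\end{definition}

If a reflection $\rho$ fixes the edge $wW_I$, then $w^{-1}\rho w$ is a reflection in $W_I=\prod_XW_X$. It therefore lies in $W_X$ for exactly one gap $X$, which we call the \emph{type} of this fixed edge. The type does not depend on the representative $w$.

\begin{lemma}\label{lem:type}
Let $e$ be an edge of $G(\Delta)$ that is fixed by $\rho$ and has type $X$. Then $e_i\in N_\rho$ if and only if $i\in D(X)$. In that case every edge through $e_i$ has type $X$.
\end{lemma}

\begin{proof}
After conjugating, $e=W_I$ and $\rho\in W_X$. The edges through $e_i$ are $uW_I$ with $u\in W_{S_i}$. Let $Y$ be the component of the subdiagram on $S_i$ that contains $X$. If $i\in D(X)$, then $Y=X$. So $W_X$ is normal in $W_{S_i}$, and all these edges are fixed and have type $X$. Otherwise $Y$ has a node that is not blank, so $\omega$ has nonzero projection on $U_Y$. The $W_Y$-orbit of this projection spans $U_Y$, which contains the root of $\rho$. Hence $\rho$ moves $u\omega$ for some $u\in W_Y$.
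\end{proof}

\subsection{Constructing norming hypergraph pairs}

Part (a) of the next proposition for $p=1$, part (b) for $I=\emptyset$, and the method of repeated folding are due to Conlon and Lee \cite{CL}. The new point is that a full component can be used to move the edges that a reflection fixes.

\begin{proposition}\label{prop:suff}
\begin{itemize}
\item[(a)] For every $\Delta$ and every $p\ge1$, the Type I pair on $G(\Delta)$ with parameter $p$ is semi-norming.
\item[(b)] If $\Delta$ is nonempty and admissible, then $(G(\Delta),\varepsilon_\Delta)$ is semi-norming, and the stable involutions of $G(\Delta)$ generate an edge-transitive group.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to treat bounded functions and finite measures. The general case follows by monotone convergence in (a), and then by dominated convergence in (b). Let $\mathcal F$ be a finite set of such functions, nonnegative in case (a). For $\chi:E\to\mathcal F$, let $t(\chi)$ denote $t_G((\chi(e)))$ in case (a) and $t_{G,\varepsilon_\Delta}((\chi(e)))$ in case (b). We claim that some constant map $\chi$ maximizes $|t(\chi)|$.

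Given a cut involution $\phi$, let $\chi^L$ equal $\chi\circ\phi$ on the edges meeting $R$, and $\chi$ on the others. Define $\chi^R$ symmetrically. The Cauchy--Schwarz inequality in the variables of the fixed vertices gives
\begin{equation}\label{eq:cs}
|t(\chi)|^2\le t(\chi^L)\,t(\chi^R),\qquad t(\chi^L),\ t(\chi^R)\ge0.
\end{equation}
This holds for every $\phi$ in case (a), and for every $\phi$ that reverses all signs in case (b). For such $\phi$, if $\chi$ is a maximizer then so is $\chi^L$. For a simple reflection $s$, with $L$ on the positive side, $\chi^L=\chi\circ P_s$. In case (a) the claim now follows from (R4).

In case (b), write $W=W'\times W''$, where $W'$ is generated by the full components. Admissibility gives $W'\ne1$. The simple reflections of $W'$ fix no edge, so they reverse all signs. Folding by them gives a $W'$-invariant maximizer. For each gap $X$, choose a node $s_X$ in a full component $Y$ with $c(Y)\subseteq D(X)$. It fixes every vertex with colour outside $D(X)$. For a simple reflection $s\in W''$ define
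$$\tilde s(v)=\begin{cases}s_Xv&\text{if $v\in N_s$ and the edges through $v$ have type $X$,}\\ sv&\text{if $v\notin N_s$.}\end{cases}$$
By Lemma~\ref{lem:type}, $\tilde s$ agrees with $s$ on every edge moved by $s$, and with $s_X$ on every fixed edge of type $X$. Since $s_X$ commutes with $s$, it preserves the set of fixed edges of type $X$. Thus $\tilde s$ is an involutive automorphism that reverses all signs. It is a cut involution: add to each half of $s$ those vertices of $N_s$ of type $X$ that lie in the corresponding half of $s_X$, for every $X$.

If $\chi$ is $W'$-invariant, then the map $\chi^L$ given by $\tilde s$ equals $\chi\circ P_s$, which is again $W'$-invariant. So (R4) proves the claim. The same description shows that the stable involutions $\tilde s$ and the simple reflections of $W'$ generate an edge-transitive group.

In case (b), (\ref{eq:cs}) gives $t(f)\ge0$. Also $t(zf)=|z|^{|E|}t(f)$, because the two signs occur equally often. Expanding $t(\theta f+(1-\theta)g)$ for $0\le\theta\le1$ and applying the claim to $\mathcal F=\{f,g\}$ shows that $\{f:t(f)\le1\}$ is convex. This proves (b). In case (a), the set $\{f\ge0:t_G(f)\le1\}$ is convex for the same reason. Since $t_G$ is monotone on nonnegative functions and $|\cdot|^p$ is convex, $\{f:t_G(|f|^p)\le1\}$ is convex as well.
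\end{proof}

\section{Structure of norming hypergraph pairs}

Our main result is that Proposition~\ref{prop:suff} gives every example.

\begin{theorem}\label{thm:main}
A hypergraph pair is semi-norming if and only if it is isomorphic to one of the following.
\begin{itemize}
\item {\bf Type I:} the pair on $G(\Delta)$ with parameter $p\ge1$, where $\Delta$ is any labelled diagram. All these pairs are norming.
\item {\bf Type II:} the pair $(G(\Delta),\varepsilon_\Delta)$, where $\Delta$ is a nonempty admissible diagram. It is norming if and only if no vertex has degree one.
\end{itemize}
\end{theorem}

In the next theorem $k=2$, and the functionals are $|t_G(f)|^{1/|E|}$ and $t_G(|f|)^{1/|E|}$ on bounded real functions on $[0,1]^2$. For connected graphs, restricting to symmetric functions gives the same classes \cite[Theorem 1.3]{LS}. \emph{Twins} are vertices with the same neighbourhood.

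\begin{theorem}\label{thm:graphs}
Let $G$ be a bipartite graph without isolated vertices.
\begin{itemize}
\item[(a)] $G$ is weakly norming if and only if it is a reflection graph. For connected $G$, this holds if and only if the cut involutions generate an edge-transitive group.
\item[(b)] $G$ is norming if and only if it has no vertex of degree one and $G\cong G(\Delta)$ for an admissible $\Delta$. In this case the stable involutions generate an edge-transitive group.
\item[(c)] If $G$ is connected and norming, then it is a stable reflection graph, or all twin classes on one of its sides have even size.
\end{itemize}
\end{theorem}

\begin{example}
Label the nodes of the path $A_4$ by $\{1\},\{2\},\emptyset,\emptyset$, and add an isolated node with label $\{2\}$. The only gap has $D(X)=\{2\}$, so the diagram is admissible. Its graph is $K_5$ with each edge replaced by two paths of length two. Hence (\ref{eq:five}) is a norm.

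Suppose this were a stable reflection graph. Its reflection group would have order $|E|=40$, and would be transitive on the $20$ ordered pairs of branch vertices. A group of order $40$ has a normal subgroup of order $5$, so it would act on the branch vertices by affine maps of $\mathbb F_5$. But the affine involutions generate a group of order only $10$. Thus (C3) is false.
\end{example}

\begin{example}
The graph in (\ref{eq:three}) is a triangle with each edge replaced by three paths of length two. Exchange two branch vertices, fix the midpoints between them and the third branch vertex, and exchange the other two triples of midpoints by any bijection. These maps are stable involutions, and they generate an edge-transitive group.

The twin classes have sizes $1$ and $3$. If the graph were norming, it would therefore be a stable reflection graph, for a reflection group of order $18$. Such a group is dihedral and has no parabolic subgroup of order $6$, although the graph has vertices of degree $6$. Thus (\ref{eq:three}) is not a norm. It is not a semi-norm either, since it vanishes only at $f=0$. So the condition in (C2) is not sufficient.
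\end{example}

The two theorems are proved in Section~\ref{sec:proofs}, after four subsections of preparation. Throughout, $\K$ is $[0,\infty)$ for Type I and $\R$ for Type II.

\subsection{Positive quadratic forms}\label{sec:forms}

Let $F$ be a hypergraph, possibly with isolated vertices or with no edges. Let $a$ and $b$ be $\ell$-tuples of vertices, each without repetition, such that $a_j$ and $b_j$ have the same colour for every $j$. The two tuples may overlap. Define
$$Q_{F,a,b}(f,g)=\int g(x_a)\,g(x_b)\prod_{e\in E(F)}f(x_e).$$
Such a form, or a sum of such forms, is \emph{$\K$-positive} if it is nonnegative for every finite space $\Omega$, every $f:\Omega^k\to\K$ and every $g:\Omega^\ell\to\R$.

\begin{lemma}\label{lem:select}
If a nonempty finite sum of forms $Q_{F,a,b}$ with the same $\ell$ is $\K$-positive, then so is one of its terms.
\end{lemma}

\begin{proof}
Pass to a minimal nonempty $\K$-positive subsum $\sum_jQ_j$. Fix strictly positive $f_0,g_0$ on a finite space, and put $q_j=Q_j(f_0,g_0)>0$. Substituting $f\otimes f_0^{\otimes n}$ and $g\otimes g_0^{\otimes n}$ gives $\sum_jq_j^nQ_j(f,g)\ge0$. Letting $n\to\infty$ shows that the terms with the largest $q_j$ have a $\K$-positive sum. By minimality, all $q_j$ are equal. So on every finite space the polynomials $Q_j$ agree on an open set, and hence everywhere.
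\end{proof}

\begin{lemma}\label{lem:key}
If $Q_{F,a,b}$ is $\K$-positive, then $F$ has a cut involution $\phi$, possibly the identity, with halves $L,R$ such that the following hold.
\begin{itemize}
\item[(i)] $\phi(a)=b$, the tuple $a$ avoids $R$, and every component of $L$ meets $a$.
\item[(ii)] Let $N$ be the set of fixed vertices that are neither in $a$ nor adjacent to $L$. On every finite space, for every $\K$-valued $f$ and all values of the variables outside $N$,
\begin{equation}\label{eq:fixedpart}
\int\prod_{e:\,\phi(e)=e}f(x_e)\,dx_N\ge0.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the number of vertices. If $a=b$, take $\phi=\mathrm{id}$. Then (ii) follows by letting $g$ be the indicator of a point.

Suppose $a\ne b$. We cannot have $a_i=b_j$ with $i\ne j$. Indeed, take $\Omega=V(F)$, $f=1$ and $g=\delta_a-\delta_b$. Such a coincidence would exclude both $x_a=x_b=a$ and $x_a=x_b=b$, so the integrand would be nonpositive, and it is negative at the identity map. After reordering we may therefore assume that $u=a_1$ is not in $b$ and $u'=b_1$ is not in $a$. These two vertices have the same colour, so no edge contains both. Let $F'$ be obtained by deleting $u$, $u'$ and their edges.

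The \emph{link} $\Lambda$ of $u$ consists of the set $A$ formed by $a_2,\dots,a_\ell$ and the neighbours of $u$, the tuple $(a_2,\dots,a_\ell)$, and the $(k-1)$-tuples $e-u$ for the edges $e\ni u$. Define the link $\Lambda'$ of $u'$, on a set $A'$, using $b$. Both $A$ and $A'$ lie in $V(F')$. Take indeterminates $\xi_y$ for $y\in\Omega^{\ell-1}$ and $\zeta_y$ for $y\in\Omega^{k-1}$. To $x:A\to\Omega$ attach the monomial
$$M_\Lambda(x)=\xi_{(x_{a_2},\dots,x_{a_\ell})}\prod_{e\ni u}\zeta_{x_{e-u}},$$
and define $M_{\Lambda'}$ likewise.

\emph{Step 1.} For every real function $\gamma$ on these monomials and every $\K$-valued $f$,
\begin{equation}\label{eq:gamma}
\int_{\Omega^{V(F')}}\gamma(M_\Lambda(x))\,\gamma(M_{\Lambda'}(x))\prod_{e\in E(F')}f(x_e)\ge0.
\end{equation}
Distinct monomials are linearly independent as functions on the positive orthant. Hence there are finitely many positive points $(\xi^z,\zeta^z)$ and reals $c_z$ such that $\gamma(M)=\sum_zc_zM(\xi^z,\zeta^z)$ for all the monomials concerned. Add the indices $z$ to $\Omega$ as new points of mass $\delta$. For $y\in\Omega^{k-1}$, give $f$ the value $\zeta^z_y$ on the tuple obtained by inserting $z$ into $y$ at the colour of $u$. Let $f$ vanish on the other new tuples. Put $g(z,y)=c_z\xi^z_y/\delta$ for $y\in\Omega^{\ell-1}$, and $g=0$ elsewhere.

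In $Q_{F,a,b}(f,g)$, both $u$ and $u'$ must be sent to new points. The maps that send no other vertex to a new point contribute exactly the integral in (\ref{eq:gamma}). The remaining maps contribute $O(\delta)$. Let $\delta\to0$.

\emph{Step 2.} Apply (\ref{eq:gamma}) on $\Omega\times[n]$, with the uniform probability measure on $[n]$ and with $f$ independent of the second coordinates. If $\gamma$ is bounded independently of $n$, the non-injective maps contribute $O(1/n)$. Every vertex of a link occurs in one of its tuples. So two \emph{injective} maps, each defined on $\Lambda$ or $\Lambda'$, have the same monomial exactly when they differ by an isomorphism of links.

Suppose $\Lambda\not\cong\Lambda'$. Take $f=1$, and let $\gamma$ be $1$ on the monomials of injective maps of $\Lambda$, $-1$ on those of $\Lambda'$, and $0$ elsewhere. This contradicts (\ref{eq:gamma}) for large $n$. Thus $\Lambda\cong\Lambda'$.

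Now let $g':\Omega^A\to\R$ be arbitrary. For an injective $\tilde x:A\to\Omega\times[n]$ with first coordinate $x$, set
$$\gamma(M_\Lambda(\tilde x))=\sum_{\theta\in\mathrm{Aut}(\Lambda)}g'(x\circ\theta).$$
This is well defined, and we let $\gamma$ vanish on all other monomials. Enumerate $A$, so that maps defined on $A$ become tuples. As $n\to\infty$, (\ref{eq:gamma}) gives
$$\sum_{\theta\in\mathrm{Aut}(\Lambda)}\ \sum_{\theta':\Lambda\cong\Lambda'}Q_{F',\theta,\theta'}(f,g')\ge0.$$
By Lemma~\ref{lem:select}, some $Q_{F',\theta,\theta'}$ is $\K$-positive.

\emph{Step 3.} The induction hypothesis gives a cut involution $\phi'$ of $F'$ with halves $L',R'$. Its restriction to $A$ is the isomorphism $\theta'\theta^{-1}:\Lambda\to\Lambda'$. The set $A$ avoids $R'$, and hence $A'$ avoids $L'$. Extend $\phi'$ by exchanging $u$ and $u'$. The result is a cut involution of $F$ with halves $L'\cup\{u\}$ and $R'\cup\{u'\}$, and it sends $a$ to $b$. Each component of $L'$ meets $A$, so it contains a vertex of $a$ or a neighbour of $u$. This gives (i). The fixed edges and the set $N$ are the same as for $\phi'$, which gives (ii).
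\end{proof}

\subsection{The second variation of the H\"older inequality}

For distinct edges $e,e'$ of $G$, let $Q_{e,e'}$ be the form $Q_{F,e,e'}$, where $F$ is $G$ with these two edges deleted and all vertices kept. Call a mirror $\phi$ \emph{$\K$-positive} if (\ref{eq:fixedpart}) holds with $N=N_\phi$. This depends only on its halves, and it is automatic for $\K=[0,\infty)$.

If $Q_{e,e'}$ is $\K$-positive, then the involution of Lemma~\ref{lem:key} is a $\K$-positive mirror of $G$ that exchanges $e$ and $e'$. Indeed, $e$ avoids $R$, $e'$ avoids $L$, the edge $e$ joins up the components of $L$, and $N=N_\phi$.

\begin{definition}
$G$ is \emph{$\K$-reflective} if for every $\emptyset\ne J\subsetneq E$ there are $e\in J$ and $e'\notin J$ such that $Q_{e,e'}$ is $\K$-positive and no mirror preserving $J$ separates $e$ from $e'$.
\end{definition}

Taking $J$ to be an orbit shows that \emph{the $\K$-positive mirrors of a $\K$-reflective hypergraph generate an edge-transitive group}. The condition on separation will allow us to pass to a tensor factor.

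Give $\R^V$ the inner product $\langle u,u'\rangle=\sum_v\deg(v)u(v)u'(v)$. Put
$$\hat u(e)=\sum_{v\in e}u(v),\qquad \eta_e=\sum_{v\in e}\frac{\delta_v}{\deg v},\qquad (Tu)(v)=\frac1{\deg v}\sum_{e\ni v}\hat u(e).$$
Then $\hat u(e)=\langle u,\eta_e\rangle$ and $\langle Tu,u'\rangle=\sum_e\hat u(e)\hat u'(e)$. The operator $T$ is self-adjoint, commutes with automorphisms, has nonnegative entries, and satisfies $T1=k1$. Its spectrum lies in $[0,k]$. Write $T_A$ for its principal submatrix on $A\subseteq V$. If $\phi$ is a mirror and $u\circ\phi=-u$, then
\begin{equation}\label{eq:odd}
(Tu)|_L=T_L(u|_L),
\end{equation}
and $T_L$ is irreducible because $L$ is connected.

We shall use Gaussian test functions. For $\nu>k$ and $\tau>0$, define on $\R^k$
$$f_0(z)=\exp\Big(\tfrac12\big(\textstyle\sum_iz_i\big)^2-\tfrac\nu2\sum_iz_i^2\Big),\qquad g_0(z)=f_0(z)\exp\big(\tau\textstyle\sum_iz_i\big).$$
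Put $y=(\nu-T)^{-1}(\eta_e+\eta_{e'})$ and $\kappa(e,e')=\langle y,\eta_e+\eta_{e'}\rangle$. Completing the square shows that the integrand of $Q_{e,e'}(f_0,g_0)$ at $z\in\R^V$ is
\begin{equation}\label{eq:gauss}
\exp\big(\tfrac12\tau^2\kappa(e,e')\big)\,\exp\big(-\tfrac12\langle z-\tau y,(\nu-T)(z-\tau y)\rangle\big).
\end{equation}
By taking Riemann sums, $\K$-positivity extends to the functions on $\Omega\times\R$ used below, which are bounded continuous multiples of $f_0$ and $g_0$.

\begin{lemma}\label{lem:reflective}
Suppose that $t_G((f_e))\le\frac1{|E|}\sum_et_G(f_e)$ for all $\K$-valued functions on finite spaces. Then $G$ is $\K$-reflective.
\end{lemma}

\begin{proof}
Fix $J$, and put $\vartheta=|J|/|E|$. Let $f$ take values in the interior of $\K$, and let $g$ be real. Apply the hypothesis with $f+\delta g$ on $J$ and $f$ on the other edges. Equality holds at $\delta=0$. Write $\partial_e=\int g(x_e)\prod_{d\ne e}f(x_d)$. Comparing first and second derivatives at $\delta=0$ gives
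$$\sum_{e\in J}\partial_e=\vartheta\sum_{e\in E}\partial_e,\qquad \sum_{\substack{e,e'\in J\\ e\ne e'}}Q_{e,e'}\le\vartheta\sum_{e\ne e'}Q_{e,e'}.$$
The first relation is an identity in $f$. Differentiating it in the direction $g$ gives $\sum_{e\in J}\sum_{e'\ne e}Q_{e,e'}=\vartheta\sum_{e\ne e'}Q_{e,e'}$. By subtraction and continuity, $\sum_{e\in J,\,e'\notin J}Q_{e,e'}$ is $\K$-positive.

Substitute $f\otimes f_0$ and $g\otimes g_0$, and let $\tau\to\infty$. By (\ref{eq:gauss}), the sum over those pairs in $J\times(E\setminus J)$ that maximize $\kappa$ is $\K$-positive. By Lemma~\ref{lem:select}, so is $Q_{e,e'}$ for one such pair.

Suppose that a mirror $\phi$ preserves $J$, that $e$ meets $L$, and that $e'$ meets $R$. Then $e''=\phi(e')$ lies outside $J$ and meets $L$. Applying (\ref{eq:odd}) to $\eta_{e''}-\eta_{e'}$, we obtain
$$\kappa(e,e'')-\kappa(e,e')=2\big\langle\eta_e,(\nu-T)^{-1}(\eta_{e''}-\eta_{e'})\big\rangle=2\sum_{j\ge0}\nu^{-j-1}\big\langle\eta_e|_L,\,T_L^j(\eta_{e''}|_L)\big\rangle.$$
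This is positive because $T_L$ is irreducible, contradicting maximality.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $Q_{e,e'}$ be $\K$-positive. Let $h$ be the orthogonal projection of $\eta_e+\eta_{e'}$ on an eigenspace of $T$, and suppose $\hat h(e)=\hat h(e')$. Let $G'$ be formed by the edges $d$ with $\hat h(d)=\hat h(e)$. Then the form $Q_{e,e'}$ of $G'$ is $\K$-positive.
\end{lemma}

\begin{proof}
We have $\hat y(d)=\sum_\lambda\hat h_\lambda(d)/(\nu-\lambda)$, where the $h_\lambda$ are the spectral components of $\eta_e+\eta_{e'}$. So for all but finitely many $\nu$, the equality $\hat y(d)=\hat y(d')$ implies $\hat h(d)=\hat h(d')$. Fix such a $\nu>k$. Choose a continuous $\xi:\R\to[0,1]$ such that $\xi(\hat y(d))$ is $1$ on the edges of $G'$ and $0$ on the other edges. On $\Omega\times\R$, apply positivity to $g\otimes g_0$ and the $\K$-valued function
$$(x,z)\mapsto f_0(z)\Big(1+\xi\big(\tau^{-1}\textstyle\sum_iz_i\big)\,(f(x)-1)\Big).$$
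Divide by the integral of (\ref{eq:gauss}). Under the resulting Gaussian distribution, $z/\tau\to y$ in probability as $\tau\to\infty$. The limit is the required form of $G'$ at $(f,g)$, multiplied by a power of $\mu(\Omega)$.
\end{proof}

\subsection{Splitting off a reflection hypergraph}\label{sec:split}

Suppose $|E|\ge2$. Let $\mathcal M$ be a set of mirrors that is invariant under conjugation by automorphisms and generates an edge-transitive group $\Gamma$. For $\phi\in\mathcal M$, let $\lambda_\phi\ge1$ be the Perron eigenvalue of $T_L$. Extend a positive Perron vector to a function $r_\phi$ with $r_\phi\circ\phi=-r_\phi$. By (\ref{eq:odd}), $r_\phi$ is an eigenvector of $T$. It is positive on $L$, negative on $R$, and zero elsewhere. Put
$$\lambda=\max_{\phi\in\mathcal M}\lambda_\phi,\qquad U=\ker(T-\lambda)\cap1^\perp.$$
Define $\pi:V\to U$ by $\langle\pi(v),u\rangle=u(v)$ for $u\in U$. This map is $\Gamma$-equivariant, and $\pi(e):=\sum_{v\in e}\pi(v)$ is the projection of $\eta_e$ on $U$.

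\begin{lemma}\label{lem:eigen}
The largest eigenvalue of $T$ on $1^\perp$ is $\lambda$. A mirror $\phi\in\mathcal M$ acts on $U$ as the reflection with root $r_\phi$ if $\lambda_\phi=\lambda$, and trivially otherwise. Hence $\Gamma$ acts on $U$ as a nontrivial finite reflection group $W$, and $W$ has no nonzero fixed vector. Every reflection of $W$ is induced by a member of $\mathcal M$ whose halves are the preimages under $\pi$ of the two open sides of its wall.
\end{lemma}

\begin{proof}
Let $Tu=\lambda'u$ with $\lambda'\ge\lambda$. By (\ref{eq:odd}), the restriction of $u-u\circ\phi$ to $L$ lies in $\ker(T_L-\lambda')$. By the Perron--Frobenius theorem, $u-u\circ\phi$ vanishes unless $\lambda'=\lambda=\lambda_\phi$, and in that case it is a multiple of $r_\phi$. Since $\phi$ acts orthogonally and $r_\phi\perp1$, this gives the action on $U$. It also shows that $u$ is $\Gamma$-invariant if $\lambda'>\lambda$.

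If $u\perp1$ is $\Gamma$-invariant, then $\hat u$ is constant with sum $\langle u,1\rangle=0$, so $Tu=0$. This proves the first assertion, and shows that $W$ has no nonzero fixed vector. The last assertion follows from (R2) and $\langle\pi(v),r_\phi\rangle=r_\phi(v)$.
\end{proof}

Fix a closed chamber $C$ of $W$. Each $\pi(V_i)$ is a $W$-orbit; let $\omega_i$ be its point in $C$. Label the diagram of $W$ by $c(s)=\{i:s\omega_i\ne\omega_i\}$. No component is entirely blank, because $\pi(V)$ spans $U$. Call this labelled diagram $\Delta_1$, and put $G_1=G(\Delta_1)$. The \emph{fibre} over the edge $(w\omega_1,\dots,w\omega_k)$ of $G_1$ is the subhypergraph of $G$ induced on $\bigcup_i\{v\in V_i:\pi(v)=w\omega_i\}$. Let $G_0$ be the fibre for $w=1$.

\begin{lemma}\label{lem:split}
There is an isomorphism $G\cong G_1\otimes G_0$ whose first coordinate is $\pi$. Moreover, $G_0$ has fewer edges than $G$.
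\end{lemma}

\begin{proof}
If no wall strictly separates two points of a finite set, then any closed chamber containing their sum contains them all. By Lemma~\ref{lem:eigen}, this applies to the images of the vertices of an edge. By (R1), these images are then $w\omega_1,\dots,w\omega_k$ for some $w$. So the fibres partition $E$.

For each simple reflection $s$, choose $\phi_s\in\mathcal M$ inducing it, with $R$ on the negative side. Let $\Phi_s:V\to V$ equal $\phi_s$ on $R$ and the identity elsewhere. Then $\pi\circ\Phi_s=P_s\circ\pi$. A fibre does not meet both halves of $\phi_s$. Hence, on any one fibre, $\Phi_s$ agrees with either $\mathrm{id}$ or $\phi_s$, and maps it isomorphically onto a fibre.

Compose the maps $\Phi_s$ as in (R4). The resulting map $\sigma$ sends every fibre isomorphically onto $G_0$. Therefore $v\mapsto(\pi(v),\sigma(v))$ is bijective on the vertices of each colour and on edges. Finally, $G_1$ has at least two edges, since $\Delta_1$ has a node that is not blank.
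\end{proof}

We identify $G$ with $G_1\otimes G_0$. For each reflection $\rho\in W$, the automorphism $\rho\otimes\mathrm{id}$ is a mirror with the same halves as a member of $\mathcal M$.

\begin{lemma}\label{lem:inherit}
If $G$ is $\K$-reflective, then so is $G_0$.
\end{lemma}

\begin{proof}
Let $\emptyset\ne J_0\subsetneq E(G_0)$. Take the pair $e,e'$ that the definition provides for $J=E(G_1)\times J_0$. The mirrors $\rho\otimes\mathrm{id}$ preserve $J$, so no wall strictly separates $\pi(e)$ and $\pi(e')$. These points lie in one closed chamber and one orbit, so they are equal. Thus $e$ and $e'$ lie in the same fibre $G'\cong G_0$.

The projection $h$ of $\eta_e+\eta_{e'}$ on $\ker(T-\lambda)$ is $2\pi(e)$ plus a constant function. So $\hat h(d)=2\langle\pi(e),\pi(d)\rangle+\mathrm{const}$. All $\pi(d)$ have the same length, and hence $\hat h(d)=\hat h(e)$ exactly for the edges of $G'$. By Lemma~\ref{lem:restrict}, the form $Q_{e,e'}$ of $G'$ is $\K$-positive.

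Suppose that a mirror $\psi$ of $G_0$ preserves $J_0$ and separates the images of $e$ and $e'$. The copy in $G'$ of a half of $\psi$ is connected, so it lies in one component of a half of the cut involution $\mathrm{id}\otimes\psi$. The mirror of $G$ given by this component separates $e$ from $e'$. It sends each edge $d$ to $d$ or to $(\mathrm{id}\otimes\psi)(d)$, so it preserves $J$. This contradicts the choice of $e,e'$.
\end{proof}

\subsection{Endomorphisms and admissible diagrams}

For $D\subseteq[k]$, a \emph{$D$-endomorphism} is an endomorphism that fixes every vertex outside $V_D$. It is \emph{nontrivial} if it is not the identity. In the setting of Section~\ref{sec:split}, let $U^D$ be the $W$-invariant subspace of functions in $U$ that are supported on $V_D$.

\begin{lemma}\label{lem:descend}
Let $\psi$ be a nontrivial $D$-endomorphism of $G$ such that $u\circ\psi=u$ for all $u\in U^D$. Then $G_0$ has a nontrivial $D$-endomorphism.
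\end{lemma}

\begin{proof}
Consider the equivalence relation generated by $v\sim\psi'(v)$ for all $D$-endomorphisms $\psi'$. Automorphisms permute its classes. Let $\mathcal U$ be the space of functions that are constant on classes. We first show that $T\mathcal U\subseteq\mathcal U$.

The \emph{pattern} of an edge is the tuple of classes of its vertices. Let $\Sigma(v)$ be the set of patterns of edges through $v$. Each $\psi'$ preserves patterns, so $\Sigma(v)\subseteq\Sigma(\psi'(v))$. Equality holds, because automorphisms are transitive on each colour and the two sets therefore have the same size. The stabilizer of $v$ is transitive on the edges through $v$, so every pattern in $\Sigma(v)$ occurs equally often at $v$. For $u\in\mathcal U$, the value $(Tu)(v)$ thus depends only on $\Sigma(v)$. Hence $Tu\in\mathcal U$.

The space $\mathcal U$ contains the constants, and it contains $\delta_v$ for $v\notin V_D$. Being $T$-invariant, it contains $\pi(v)$ for these $v$. These vectors span the orthogonal complement of $U^D$ in $U$. So $u\circ\psi=u$ for every $u\in U$, that is, $\pi\circ\psi=\pi$. Thus $\psi$ maps every fibre into itself, and it is nontrivial on one of them.
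\end{proof}

\begin{lemma}\label{lem:even}
Let $E^*\subseteq E$ contain all edges that meet a set $N^*\subseteq V$. Suppose that $\int\prod_{d\in E^*}f(x_d)\,dx_{N^*}\ge0$ on every finite space, for every real $f$ and all values of the other variables. Then for each $e\in E^*$ there is an endomorphism that fixes the vertices outside $N^*$, maps $N^*$ into itself, and sends an even number of edges of $E^*$ to $e$.
\end{lemma}

\begin{proof}
Take $\Omega=V$, with mass $1$ on the points of $N^*$ and mass $\delta$ elsewhere. Put $x_v=v$ for $v\notin N^*$. Let $f$ be $-1$ at $e$, $1$ on the other edges, and $0$ elsewhere. As $\delta\to0$, the integral tends to $\sum_\psi(-1)^{|\{d\in E^*:\,\psi(d)=e\}|}$, where $\psi$ runs over the endomorphisms with the first two properties. The identity contributes $-1$, so some other term is $+1$.
\end{proof}

\begin{proposition}\label{prop:admissible}
If $G$ is $\R$-reflective, then $G\cong G(\Delta)$ for an admissible $\Delta$ with the following property.
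\begin{itemize}
\item[$(*)$] Whenever $G$ has a nontrivial $D$-endomorphism, $\Delta$ has a full component $Y$ with $c(Y)\subseteq D$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $|E|$. For a single edge, take the empty diagram. Otherwise apply Section~\ref{sec:split} with $\mathcal M$ the set of $\R$-positive mirrors. By Lemma~\ref{lem:inherit} and induction, $G_0\cong G(\Delta_0)$, where $\Delta_0$ is admissible and satisfies $(*)$. Hence $G\cong G(\Delta_1\sqcup\Delta_0)$.

A \emph{$D$-sunflower} is a hypergraph whose edges coincide in the colours outside $D$ and are pairwise different in each colour of $D$. Call a component $Y$ of $\Delta_1$ \emph{exceptional} if $G(Y)$ is a $c(Y)$-sunflower with an even number $m\ge4$ of edges. The dihedral group of order $m$, with both nodes labelled $c(Y)$, gives the same sunflower. Let $\Delta$ be obtained from $\Delta_1\sqcup\Delta_0$ by making this replacement for every exceptional component. Then $G\cong G(\Delta)$, and the new components are full.

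To prove admissibility, let $X$ be a gap of $\Delta_1$ and put $D=D(X)$. By $(*)$ for $\Delta_0$, it suffices to show that either $X$ lies in an exceptional component or $G_0$ has a nontrivial $D$-endomorphism.

Choose $s\in X$. The mirror $\phi=s\otimes\mathrm{id}$ is $\R$-positive. Write $N=N_\phi$, and put $D_d=\{i:d_i\in N\}$ for each edge $d$. The set $N$ consists of the vertices lying over $N_s$. By Lemma~\ref{lem:type}, an edge $e$ of the fibre $G_0$ is fixed and has $D_e=D$, and any two edges through a common vertex of $N$ have the same set $D_d$. Let $N'$ be the set of vertices of $N$ on edges with $D_d=D$. It is a union of components of $V_D$.

Apply Lemma~\ref{lem:even} to $N$, the fixed edges, and $e$. The endomorphism that it gives preserves the sets $D_d$. It either moves $e$ or sends another edge to $e$, so it moves a vertex of $N'$. Keep it on $N'$ and replace it by the identity elsewhere. This gives a nontrivial $D$-endomorphism $\psi$ of $G$. In particular, $D$ and $N'$ are nonempty.

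An edge moved by $\phi$ avoids $N'$. So $V_D$ has components $K_1,\dots,K_m$ with $m\ge2$. Every edge meets exactly one of them, and $\Gamma$ permutes them transitively. The largest eigenvalue of $T_{V_D}$ is $|D|$, with eigenspace spanned by the indicators $1_{K_j}$. On the subspace
$$Z=\Big\{\sum_jb_j1_{K_j}:\ \sum_jb_j=0\Big\}\subseteq1^\perp,$$
the Rayleigh quotient of $T$ equals $|D|$. By Lemma~\ref{lem:eigen}, $\lambda\ge|D|$. Every element of $U^D$ restricts to an element of $\ker(T_{V_D}-\lambda)$. So if $\lambda>|D|$, then $U^D=0$, and Lemma~\ref{lem:descend} applied to $\psi$ gives what we need.

Suppose that $\lambda=|D|$. Then the vectors of $Z$ maximize the Rayleigh quotient on $1^\perp$, so $U^D=Z$. Each member of $\mathcal M$ acts on $Z$ trivially or as a reflection, and hence permutes the $K_j$ trivially or by a transposition. A transitive group generated by transpositions is the full symmetric group. Thus $Z$ is irreducible, and $Z=U_Y$ for a component $Y$ of $\Delta_1$, by (R3). The projection of $\pi(v)$ on $Z$ is zero for $v\notin V_D$. For $v\in K_j$ it depends only on $j$, and it determines $j$. Therefore $G(Y)$ is a $D$-sunflower with $m$ edges, and $c(Y)=D$. Since $G(Y)$ is a tensor factor, $G$ consists of $m$ copies of one hypergraph glued along $V\setminus V_D$, the $j$th copy being formed by the edges that meet $K_j$.

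Since $T(1_{K_i}-1_{K_j})$ vanishes outside $V_D$, each vertex outside $V_D$ lies in equally many edges of each copy. It is therefore adjacent to $N'$, and so it is fixed by $\phi$. Hence the root of $s$ lies in $U^D=U_Y$, and $X\subseteq Y$. The halves of $\phi$ are connected unions of the sets $K_j$, so we may take them to be $K_1$ and $K_2$. Then $N=K_3\cup\dots\cup K_m$, and $m\ge3$.

If $m$ is even, then $Y$ is exceptional. Suppose that $m$ is odd. The integral (\ref{eq:fixedpart}) for $\phi$ is the $(m-2)$th power of the corresponding integral for one copy, so the latter is nonnegative. Lemma~\ref{lem:even} with $N^*=K_3$ gives a nontrivial $D$-endomorphism that maps each $K_j$ into itself. It fixes every function in $U^D=Z$, so Lemma~\ref{lem:descend} applies. This proves that $\Delta$ is admissible.

It remains to prove $(*)$. Let $D$ now be any set for which $G$ has a nontrivial $D$-endomorphism. If $U^D=0$, use Lemma~\ref{lem:descend} and $(*)$ for $\Delta_0$. Otherwise $U^D\supseteq U_Y$ for some component $Y$ of $\Delta_1$. Then $\omega_i\perp U_Y$ for $i\notin D$, so $c(Y)\subseteq D$. If $Y$ is full or exceptional, we are done. If not, $Y$ is a component of $\Delta$ containing a gap $X$. As $D(X)\subseteq c(Y)\subseteq D$, admissibility supplies the required component.
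\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:graphs}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The listed pairs are semi-norming by Proposition~\ref{prop:suff}. Conversely, let $H$ be a semi-norming pair on $G$. By Theorem~\ref{thm:hatami}, the inequality of arithmetic and geometric means, and Lemma~\ref{lem:reflective}, $G$ is $[0,\infty)$-reflective in Type I and $\R$-reflective in Type II.

In Type I we use induction on $|E|$. A single edge comes from the empty diagram. Otherwise take $\mathcal M$ to be the set of all mirrors. Lemmas~\ref{lem:split} and~\ref{lem:inherit} give $G\cong G(\Delta_1)\otimes G(\Delta_0)=G(\Delta_1\sqcup\Delta_0)$.

In Type II, Proposition~\ref{prop:admissible} lets us assume that $G=G(\Delta)$ with $\Delta$ admissible. Since $t_G(-1)\ge0$, the number of edges is even, so $\Delta$ is nonempty. It remains to show that the signs are unique up to isomorphism, which for graphs is \cite[Theorem 1.2]{LS}. Put $H=(G,\varepsilon)$ and $H'=(G,\varepsilon_\Delta)$. We can write $t_{G,\varepsilon_\Delta}(f)=t_{G,\varepsilon}((f_e))$ with $f_e\in\{f,\overline f\}$. As $\|\overline f\|_H=\|f\|_H$, Theorem~\ref{thm:hatami} gives $\|f\|_{H'}\le\|f\|_H$. By symmetry, equality holds. Take $\Omega=V$ with counting measure, and compare the two integrals as polynomials in the values of $f$ and $\overline f$. The monomial that the identity map contributes for $H$ is contributed for $H'$ by some map $V\to V$. This map permutes the edges, hence also the vertices, and carries $\varepsilon_\Delta$ to $\varepsilon$. So $H\cong H'$.

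Finally, suppose $\|f\|_H=0$. Apply Theorem~\ref{thm:hatami} with $|f|^p$ (Type I) or $f$ (Type II) on one edge, and the indicator of a box $A=A_1\times\dots\times A_k$ of finite positive measure on the others. In Type I this gives $\int_A|f|^p=0$. In Type II it gives $\int_Af=0$, provided that every degree is at least two. In both cases $f=0$ almost everywhere. If a vertex of colour $i$ in a Type II pair has degree one, then $\|f\|_H=0$ whenever $f$ has integral zero in its $i$th variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The inequality $|t_G((f_e))|\le\prod_e|t_G(f_e)|^{1/|E|}$ holds for nonnegative functions if $G$ is weakly norming, and for real functions if $G$ is norming \cite[Theorem 2.8]{H10}. In the second case $t_G$ has no zero on the connected set of nonzero functions, so $t_G\ge0$. Step functions represent all finite spaces up to scaling, so Lemma~\ref{lem:reflective} applies. The first statement of (a) and all of (b) now follow from the preceding proof and Proposition~\ref{prop:suff}.

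The cut involutions of a reflection graph generate a group containing the image of $W$, which is edge-transitive. Conversely, let $G$ be connected and edge-transitive under its cut involutions, with $|E|\ge2$. Apply Lemma~\ref{lem:split} to the set $\mathcal M$ of all mirrors. Both $G_1$ and $G_0$ are connected. Let $J_0$ be an edge orbit of the group $\Gamma_0$ generated by the cut involutions of $G_0$. We show that every mirror $\phi$ of $G$ preserves $J=E(G_1)\times J_0$. It follows that $J_0=E(G_0)$, and induction on $|E|$ completes the proof of (a).

If $\phi$ acts trivially on $U$, it restricts to a cut involution of each fibre, and so it preserves $J$. Otherwise $\phi$ acts as a reflection $\rho$, and $(\rho\otimes\mathrm{id})\circ\phi$ has the form $(z,v)\mapsto(z,\theta_zv)$. Here $(\theta_z,\theta_{z'})$ is an automorphism of $G_0$ for every edge $zz'$ of $G_1$. Since $G_1$ is connected, some $z$ lies on the wall of $\rho$, and for this $z$ we have $\theta_z=\mathrm{id}$. If $\theta_z$ preserves each twin class, then it preserves each neighbourhood on its side, so $\theta_{z'}$ preserves each twin class for every neighbour $z'$ of $z$. By connectivity, all $\theta_z$ preserve each twin class. A transposition of twins is a cut involution, so every $(\theta_z,\theta_{z'})$ lies in $\Gamma_0$. Thus $\phi$ preserves $J$.

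For (c), write $G=G(\Delta)$ with $\Delta$ admissible. Connectivity gives $W_{S_1\cup S_2}=W$, so no node has label $\{1,2\}$. If there is no gap, then $G$ is a stable reflection graph. If $X$ is a gap, then $|D(X)|\le1$, so some full component $Y$ has $c(Y)=\{i\}$. The tensor factor $G(Y)$ is a star with $|W_Y|$ leaves of colour $i$. Hence every twin class of colour $i$ has size divisible by the even number $|W_Y|$.
\end{proof}

\section{Geometry of the hypergraph norms}\label{sec:geometry}

Hatami proved the $|H|$-Hanner inequality for Type II pairs, and for Type I pairs whose parameter is an even integer. He showed that it fails for parameters below $2$ when $|H|\ge2$, and conjectured that it holds for every parameter $p\ge2$ \cite[Conjecture 3.15]{H09}. We confirm this. The proof does not need the classification.

\begin{theorem}\label{thm:hanner}
Let $H$ be a norming pair of Type I with parameter $p\ge2$, and put $q=|H|$. Then
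$$\|f+g\|_H^q+\|f-g\|_H^q\le\big(\|f\|_H+\|g\|_H\big)^q+\big|\|f\|_H-\|g\|_H\big|^q.$$
\end{theorem}

We combine the lattice convexity and concavity estimates of \cite{H09} with a tangent plane argument of the kind used for $L_p$ spaces (see \cite{BCL}). This requires the following lemma.

\begin{lemma}\label{lem:concave}
For $q\ge2$, the function $\Psi(x,y)=\big((\sqrt x+\sqrt y)^q+|\sqrt x-\sqrt y|^q\big)^{2/q}$ is concave on $[0,\infty)^2$.
\end{lemma}

\begin{proof}
The function is continuous, symmetric, homogeneous of degree one, and continuously differentiable in the open quadrant. So it suffices to show that $\Psi(1,y)$ is concave for $0<y<1$. With $\sqrt y=\tanh\theta$, its derivative in $y$ is
$$2^{2/q}(\cosh q\theta)^{2/q-1}\,\frac{\sinh(q-1)\theta}{\sinh\theta}.$$
The logarithmic derivative of this expression in $\theta$ is
$$(q-1)\coth(q-1)\theta-\coth\theta-(q-2)\tanh q\theta=\int_1^{q-1}\Big(\coth r\theta-\frac{r\theta}{\sinh^2r\theta}-\tanh q\theta\Big)dr.$$
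For $z>0$ we have $z\ge\tanh z$, and so $\coth z-z/\sinh^2z\le\tanh z$. Hence the integrand is nonpositive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hanner}]
We may assume that $f$ and $g$ are nonzero. By Lemma~\ref{lem:concave} and homogeneity, there are $a,b\ge0$ such that $\Psi(x,y)\le ax+by$, with equality at $(\|f\|_H^2,\|g\|_H^2)$. Convexity of $x^{q/2}$ gives the pointwise bound
$$h:=\big(|f+g|^q+|f-g|^q\big)^{2/q}\le\Psi(|f|^2,|g|^2)\le a|f|^2+b|g|^2.$$
Let $H/2$ be the Type I pair on $G$ with parameter $p/2\ge1$. By Theorem~\ref{thm:hatami}, the set $\{u\ge0:t_G(u)\le1\}$ is convex, so $H/2$ is semi-norming, as at the end of the proof of Proposition~\ref{prop:suff}. Since $q=p|E|$, H\"older's inequality for sums of two terms gives
$$\prod_e|(f+g)(x_e)|^p+\prod_e|(f-g)(x_e)|^p\le\prod_eh(x_e)^{p/2}.$$
Integrating, we obtain
\begin{align*}
\big(\|f+g\|_H^q+\|f-g\|_H^q\big)^{2/q}&\le\|h\|_{H/2}\le a\big\||f|^2\big\|_{H/2}+b\big\||g|^2\big\|_{H/2}\\
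&=a\|f\|_H^2+b\|g\|_H^2=\Psi\big(\|f\|_H^2,\|g\|_H^2\big).\qedhere
\end{align*}
\end{proof}

\end{document}
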